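\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\sE}{\mathsf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dk}{\frac{dk}{(2\pi)^3}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}

\title[The dilute Coulomb gas in a random medium]{Interacting electrons in a random medium: the three-dimensional Coulomb gas at low density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study electrons with spin and Coulomb repulsion in a neutralizing background and an alloy-type random potential in $\R^3$. The thermodynamic limit is taken first, at a small fixed density $\rho$. The disorder may be arbitrarily weak. We prove that the ground state energy per particle equals that of free spinless electrons minus $\sqrt{\pi g}$, up to a smaller error, where $g=\rho^{1+o(1)}$ is the density of states at the Fermi level. In the ground state, the electrons singly occupy localized orbitals, and the Fermi step is smeared by a Gaussian of explicit width. Up to errors of size $\exp(-\rho^{-1/4+\eps})$, the ground state is an insulator: space splits into cells with frozen charges, the one-particle density matrix decays, and Kohn's stiffness vanishes.
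\end{abstract}

\maketitle

\section{Introduction: the model and the results}

On $L^2(\R^3)$, consider the random operator
\[
h=-\Delta+V_\omega,\qquad V_\omega(x)=\sum_{j\in\Z^3}\omega_j\,u(x-j).
\]
Here $u\ge0$ is bounded, has compact support and satisfies $\sum_ju(\cdot-j)=1$. The $\omega_j$ are i.i.d., with density $f$ and distribution function $F$. We assume
\begin{description}
\item[(H)] $f\in C^\infty(\R)$ is supported in $[0,M]$, and, for some $a,c_0,c>0$,
\[
\lim_{t\to0^+}t^a\log F(t)=-c_0,\qquad f\ge cF|\log F|.
\]
\end{description}
An example is $f(t)=C\exp(-1/(t(M-t)))$ on $(0,M)$, for any $M>0$.

Let $\mathcal N$ be the integrated density of states of $h$. For $\rho>0$, define
\begin{gather*}
E_\rho=\inf\{E;\ \mathcal N(E)\ge\rho\},\qquad
\mathcal E^0(\rho)=E_\rho-\frac1\rho\int_0^{E_\rho}\mathcal N(E)\,dE,\\
g_\rho=\rho^{-1/2}\big(\mathcal N(E_\rho+\rho^{1/2})-\mathcal N(E_\rho)\big).
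\end{gather*}
For free \emph{spinless} electrons of density $\rho$, these are the Fermi energy, the energy per particle and the density of states at the Fermi level.

\subsection{The electron gas}
For $L$ integer, let $\Lambda=(\R/L\Z)^3$. We also write $h$ for the operator on $\Lambda$, built from $L^3$ variables $\omega_j$. The periodic Coulomb potential with neutralizing background is defined by
\[
-\Delta v=4\pi(\delta_0-L^{-3}),\qquad\int_\Lambda v=0.
\]
On $\bigwedge^nL^2(\Lambda;\mathbb C^2)$, set
\[
H=H_n=\sum_{j=1}^nh_j+\sum_{j<k}v(x^j-x^k).
\]
Let $E_\omega(\Lambda,n)$ be its lowest eigenvalue. Let $\Psi$ be any measurable choice of a normalized ground state, and write $\langle X\rangle=\langle\Psi,X\Psi\rangle$. Let $\gamma$ be the one-particle density matrix of $\Psi$, summed over spin, and $\varrho$ its density. Thus $0\le\gamma\le2$ and $\tr\gamma=n$. Everything below also holds without spin.

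Throughout, $\limsup$ refers to the thermodynamic limit $L\to\infty$, $n/L^3\to\rho$.

\subsection{Two terms of the energy per particle}

\begin{theorem}\label{th:1}
For every $\eps>0$ and all sufficiently small $\rho$, one has $\rho\le g_\rho\le\rho^{1-\eps}$ and
\[
\limsup\Big|\frac{\E\,E_\omega(\Lambda,n)}n-\mathcal E^0(\rho)+\sqrt{\pi g_\rho}\,\Big|\le\rho^{7/12-\eps}.
\]
\end{theorem}

The leading term is the spinless one because the repulsion prevents double occupation of a well. The second term has size $\rho^{1/2+o(1)}$. It replaces Wigner's energy of order $-\rho^{1/3}$ for the gas without disorder. It equals $-\kappa/2$, where $\kappa=\sqrt{4\pi g_\rho}$ is the inverse screening length. This is the Debye--H\"uckel formula, with disorder rather than temperature as the source of the charge fluctuations.

\subsection{The ground state: its density matrix}
Let $\mathcal G$ be the set of orthogonal projectors in $L^2(\Lambda)$ whose range is spanned by functions with pairwise disjoint supports of diameter at most $|\log\rho|^3$. Set
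\[
\sigma_\rho=(\pi\rho^2/g_\rho)^{1/4}=\rho^{1/4+o(1)}.
\]

\begin{theorem}\label{th:2}
For every $\eps>0$ and all sufficiently small $\rho$,
\[
\limsup\frac1n\,\E\inf_{\Gamma\in\mathcal G}\|\gamma-\Gamma\|_{\tr}\le\rho^{7/24-\eps}.
\]
Moreover, for every $t\in\R$,
\[
\lim_{\rho\to0}\ \limsup\bigg|\frac{\E\tr\big[\gamma\,\one(h>E_\rho+t\sigma_\rho)\big]}{g_\rho\sigma_\rho L^3}-\int_t^\infty(s-t)\frac{e^{-s^2/2}}{\sqrt{2\pi}}\,ds\bigg|=0.
\]
\end{theorem}

So the Fermi step is convolved with a Gaussian of variance $\sigma_\rho^2$. The interaction lifts a fraction $\rho^{1/4+o(1)}$ of the electrons above $E_\rho$.

\subsection{The ground state: frozen charges}
Our last result holds beyond all orders in $\rho$. For $K\subset\Lambda$, let $Q_K=\sum_j\one_K(x^j)$. For $A\in\R^3$, let $E^A_\omega(\Lambda,n)$ be the ground state energy when $-\Delta$ is replaced by $(-i\nabla+A)^2$.

\begin{theorem}\label{th:3}
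Fix $\eps\in(0,1/4)$ and let $\rho$ be sufficiently small. Let
\[
|\log\rho|^{4/\eps}\le R\le\rho^{-1/2},\qquad\delta_R=\exp(-R^{1/2-\eps}).
\]
For $L$ large and $n/L^3$ close to $\rho$, there is a random family of disjoint sets $K\subset\Lambda$ of diameter at most $R$, with integers $q_K$, such that
\begin{equation}\label{eq:frozen}
\E\Big\langle n-\sum_KQ_K+\sum_K|Q_K-q_K|\Big\rangle\le\delta_R\,n.
\end{equation}
Furthermore,
\begin{gather}
\E\iint_{|x-y|>R}|\gamma(x,y)|^2\,dx\,dy\le\delta_R\,n,\label{eq:decay}\\
\E\big[E^A_\omega(\Lambda,n)-E_\omega(\Lambda,n)\big]\le\delta_R\,|A|^2n\qquad(A\in\R^3).\label{eq:kohn}
\end{gather}
\end{theorem}

The coefficient of $|A|^2n$ in the energy shift is Kohn's stiffness \cite{Ko}, which equals $1$ in a homogeneous gas. The choice $R=\rho^{-1/2}$ bounds it by $\exp(-\rho^{-1/4+\eps/2})$. No assumption is made on the spin sector or on a spectral gap.

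\subsection{Discussion and open questions}
Klopp and Veniaminov \cite{KV} found two terms of the ground state energy, and described the ground state, in the one-dimensional pieces model. That model has no tunneling, and its interaction has short range. Ognov \cite{Og} refined their expansion. In \cite{KV}, analogous results are conjectured for general random operators in higher dimension. Theorems~\ref{th:1} and~\ref{th:2} give such results for the physical dimension and interaction. The mechanism is different. In \cite{KV} the correction is positive and comes from rare close pairs, whereas here it is negative and collective. Theorem~\ref{th:3} shows that the conserved occupation numbers of the pieces model reappear, up to stretched exponential errors, in the presence of tunneling.

For general disordered systems, the existence of the thermodynamic limit was proved in \cite{Ve} and, for Coulomb forces, in \cite{BL}. Mean-field theories are studied in \cite{CLL,Du}. Localization with interactions is known for a fixed number of particles \cite{AW,CS} and in certain chains \cite{Ma,EK}. Grover \cite{Gr} recently proved a charge gap for the half-filled Hubbard model at strong coupling, also without assumptions on the spins. We know of no earlier low-density expansion or localization estimate for the many-body Coulomb gas in a continuum random potential.

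\subsubsection{What is not proved}
Theorem~\ref{th:3} falls short of complete localization. At fixed $\rho$, the bound on the left side of \eqref{eq:decay} stops improving at $R=\rho^{-1/2}$, and we do not show that the stiffness is exactly zero. Our estimates concern disorder averages. The identity $\sum_ju(\cdot-j)=1$ is used essentially, so Poisson potentials are not covered.

\subsubsection{Plan and sources of the proof}
Section~\ref{s:2} describes the bottom of the spectrum of $h$ by an almost Poissonian set of wells. Its probabilistic statements are proved in the appendix. Section~\ref{s:3} proves Theorem~\ref{th:1}. The guiding picture is the linear screening of random charges in the physics of doped semiconductors \cite{SE}, and the lower bound uses positive definiteness in the manner of Onsager \cite{On}. Section~\ref{s:4} deduces Theorem~\ref{th:2}.

Section~\ref{s:5} proves Theorem~\ref{th:3}. Its key step is a quantum version of Lieb's argument for the separation of classical charges \cite[Theorem 4.5]{Ro}. This yields a Schr\"odinger inequality for the density, of the kind introduced in \cite{HO}. We then use the concavity of the energy in $\omega$, in the spirit of \cite{AWe}.

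\section{Preliminaries on the one-particle operator}\label{s:2}

\subsection{The scales}
Let $\lambda_1(B)\le\lambda_2(B)\le\dots$ be the Dirichlet eigenvalues of $h$ in a ball $B$. With the constant $c_1>0$ defined in \eqref{eq:c1}, set, for $\beta>0$,
\[
\sE_\beta=\Big(\frac{c_0c_1}{\beta|\log\rho|}\Big)^{1/(a+3/2)},\qquad
\ell=\sE_1^{-1/2-\min(a,1)/4},\qquad b=\ell\,|\log\rho|^2.
\]
As $\rho\to0$, these scales satisfy
\begin{equation}\label{eq:scales}
\ell^{-2}\ll\sE_1\ll\ell^{-1},\qquad|\log\rho|^{-1}\ll\sE_1,\qquad\ell\le|\log\rho|^{2/3}.
\end{equation}

\begin{lemma}\label{le:lif}
For fixed $\beta>0$ and $k\ge1$, as $\rho\to0$,
\[
\PP\big(\lambda_1(B(0,k\ell))\le\sE_\beta\big)=\rho^{\beta+o(1)},\qquad
\PP\big(\lambda_2(B(0,k\ell))\le\sE_\beta\big)\le\rho^{2\beta+o(1)}.
\]
\end{lemma}

For a lattice site $z$, let $\lambda(z)=\lambda_1(B(z,\ell))$. Call $z$ \emph{$\beta$-low} if $\lambda(z)\le\sE_\beta$. These events are independent for sites at mutual distances larger than $3\ell$. Let $S_\beta$ be the union of the balls $B(z,\ell)$ over the $\beta$-low sites.

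Choose $\theta_z$ supported in $B(z,\ell)$ with $\sum\theta_z^2=1$ and $\sum|\nabla\theta_z|^2\le C\ell^{-2}$. The IMS formula $h=\sum\theta_zh\theta_z-\sum|\nabla\theta_z|^2$ gives
\begin{equation}\label{eq:ims}
h\ge\sE_\beta(1-\one_{S_\beta})-C\ell^{-2}.
\end{equation}
This implies an Agmon estimate.

\begin{lemma}\label{le:agmon}
Fix $\beta'<\beta$. Let $w$ be an $H^1$ function on $\Lambda$ with values in a Hilbert space, and let $p\ge0$ be a bounded function. Suppose that
\[
\langle Jw,(h-p-\sE_\beta)Jw\rangle\le\|w\nabla J\|^2
\]
for all real Lipschitz $J$. If $\Sigma$ contains $\supp p$ and $S_{\beta'}\cap\supp w$, then, for $\rho$ small,
\[
\int e^{\dist(x,\Sigma)/\ell}|w|^2\le C\big(1+\|p\|_\infty/\sE_1\big)\|w\|^2.
\]
\end{lemma}

\begin{proof}
Take $J=e^{\dist(\cdot,\Sigma)/2\ell}$. By \eqref{eq:ims},
\[
(\sE_{\beta'}-\sE_\beta-C\ell^{-2})\|Jw\|^2\le(\sE_{\beta'}+\|p\|_\infty)\|w\|^2.
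\]
We conclude with \eqref{eq:scales}.
\end{proof}

\subsection{The wells}
Fix a small $\eta>0$. We write $O(\rho^{s-})$ for a quantity bounded by $\rho^{s-k\eta}$ when $\rho\le\rho_0(\eta)$, with $k$ independent of $\eta$. This notation absorbs powers of $|\log\rho|$. Until Section~\ref{s:5}, \emph{low} means $(1-2\eta)$-low, and $E_*=\sE_{1-\eta}$.

A site $z$ is a \emph{center} if it minimizes $\lambda$ among the sites of $B(z,10b)$, ties being resolved lexicographically. Distinct centers are at least $10b$ apart. Let $E_z=\lambda_1(B(z,2b))$. A \emph{well} is a center with $E_z\le E_*$. By \eqref{eq:ims}, a well has a low site within distance $3b$, so it is itself low.

A low site $z$ is \emph{irregular} if there is a low site at a distance in $(3\ell,10b]$ from it, or if $\lambda_2(B(z,10\ell))\le\sE_{1-2\eta}$. Otherwise it is \emph{regular}. Lemma~\ref{le:lif} gives, for $z\ne z'$,
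\begin{equation}\label{eq:rare}
\PP(z\text{ is irregular})+\PP(z\text{ and }z'\text{ are wells})=O(\rho^{2-}).
\end{equation}

\begin{proposition}\label{pr:h}
Let $L\ge\rho^{-1/7}$ and $\tau=\rho^{10}$. To each regular well $z$ one can assign a normalized function $\psi_z$, supported in $B(z,b)$, such that
\begin{equation}\label{eq:orb}
\|(h-E_z)\psi_z\|\le\tau,\qquad\int|x-z|\,|\psi_z|^2\le C\ell.
\end{equation}
With $\Pi_z=|\psi_z\rangle\langle\psi_z|$, one has
\begin{equation}\label{eq:hlow}
h\ge E_*-\sum_{z\text{ regular well}}(E_*-E_z)\Pi_z-\tau-\mathcal R,
\end{equation}
where $0\le\mathcal R\le1$ and $\E\operatorname{rank}\mathcal R=O(\rho^{2-})L^3$.
\end{proposition}

\begin{proof}
Let $z$ be a regular low center. Then $S_{1-2\eta}\cap B(z,2b)\subset B(z,4\ell)$. Localize into $B(z,10\ell)$ and the complement of $B(z,4\ell)$, and use \eqref{eq:ims} on the latter. This gives
\[
\lambda_2(B(z,2b))\ge\sE_{1-2\eta}-C\ell^{-2}\ge E^+:=E_*+C'b^{-2},
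\]
where $C'$ is fixed below. If $E_z\le E^+$, Lemma~\ref{le:agmon} applies to the normalized ground state $\psi_z^0$ of $B(z,2b)$, with $p=0$ and $\Sigma=B(z,4\ell)$. Thus $\psi^0_z$ has norm $O(\rho^\infty)$ outside $B(z,b/4)$. Cut it off smoothly between the radii $b/2$ and $3b/4$, and normalize. The resulting $\psi_z$ satisfies \eqref{eq:orb}, by Caccioppoli's inequality.

Next, let $y$ be a low site with no irregular site within distance $3\ell$. Let $z$ minimize $\lambda$ within distance $3\ell$ of $y$. Both sites are regular, so every low site of $B(z,10b)$ is within $3\ell$ of $y$. Hence $z$ is a regular low center.

For each regular low center, take $\vartheta_z$ supported in $B(z,2b)$ and equal to $1$ on $B(z,b)$. Complete this family by $\vartheta_\infty$, so that $\sum\vartheta^2=1$ and $\sum|\nabla\vartheta|^2\le C'b^{-2}$. Then
\[
\vartheta_zh\vartheta_z\ge E^+\vartheta_z^2-(E^+-E_z)_+|\vartheta_z\psi_z^0\rangle\langle\vartheta_z\psi_z^0|,\qquad
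\vartheta_\infty h\vartheta_\infty\ge E^+\vartheta_\infty^2-\mathcal R.
\]
The second bound is proved like \eqref{eq:ims}, with $\mathcal R=\sE_{1-2\eta}\sum_y\vartheta_\infty\theta_yP_y\theta_y\vartheta_\infty$. Here $y$ runs over the sites within $3\ell$ of an irregular site. The operator $P_y$ is the spectral projector below $\sE_{1-2\eta}$ of the Dirichlet Laplacian in $B(y,\ell)$. Its rank is at most $C\ell^3$, so the bound on the rank of $\mathcal R$ follows from \eqref{eq:rare}.

The localization error vanishes on the balls $B(z,b)$, so it is at most $C'b^{-2}(1-\sum\Pi_z)$. Replacing $\vartheta_z\psi_z^0$ by $\psi_z$ costs at most $\tau$, since the balls $B(z,2b)$ are disjoint. Therefore
\[
h\ge\sum E_z\Pi_z+E_*\Big(1-\sum\Pi_z\Big)-\tau-\mathcal R,
\]
with sums over $E_z\le E^+$. Omitting the centers with $E_z>E_*$ only lowers the right side.
\end{proof}

\subsection{The statistics of the wells}
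Let $\nu(E)=\PP(0\text{ is a center and }E_0\le E)$.

\begin{proposition}\label{pr:nu}
The function $\nu$ is smooth and has the following properties.
\begin{enumerate}
\item On $(-\infty,E_*]$, the functions $\nu$, $\nu'$ and $\nu''$ are $O(\rho^{1-})$.
\item On $(-\infty,\sE_{1-\eta/2}]$, one has $\mathcal N=\nu+O(\rho^{2-})$.
\item There is $\mu=\sE_1(1+o(1))$ with $\nu(\mu)=\rho$, and $g:=\nu'(\mu)\ge c\rho|\log\rho|$.
\end{enumerate}
\end{proposition}

It follows that
\begin{equation}\label{eq:dict}
\begin{gathered}
E_\rho=\mu+O(\rho^{1-}),\qquad g_\rho=g+O(\rho^{3/2-}),\\
\mathcal F:=\mu\rho-\int_{-\infty}^\mu\nu(E)\,dE=\rho\,\mathcal E^0(\rho)+O(\rho^{2-}).
\end{gathered}
\end{equation}

Let $\mathcal P=\{(x_i,E_i)\}$ be a Poisson process on $\Lambda\times[0,E_*]$ with intensity $dx\,d\nu(E)$. We say that the point $i$ and a regular well $z$ are \emph{matched} if $x_i$ is the only point in $z+[0,1)^3$ and $E_i=E_z$. We then write $\psi_i$, $\Pi_i$ and $B_i$ for $\psi_z$, $\Pi_z$ and $B(z,b)$.

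\begin{proposition}\label{pr:poisson}
One can couple $\omega$ and $\mathcal P$ so that the expected number of unmatched points and unmatched wells is $O(\rho^{2-})L^3$.
\end{proposition}

\section{The expansion of the ground state energy}\label{s:3}

In this section and the next, $L$ is large at fixed $\rho$, and terms $o(L^3)$ are absorbed in the errors.

\subsection{The screened potential}
Set $m=\rho^{1/3}$, $\kappa=\sqrt{4\pi g}$ and $\theta(k)=e^{-k^2/4m^2}$. We use Ewald's splitting
\[
v=Y+Z-\frac{\pi}{m^2L^3}.
\]
Here $Y\ge0$ is the periodization of $\operatorname{erfc}(m|x|)/|x|$, so that $\int Y=\pi/m^2$. The function $Z$ has Fourier transform $4\pi\theta(k)/k^2$ for $k\ne0$, and mean zero. The form $D(\xi)=\frac12\iint Z(x-y)\,d\xi\,d\xi$ is non-negative. For any $N$ points,
\begin{equation}\label{eq:ewald}
\sum_{j<k}v(x^j-x^k)=\sum_{j<k}Y(x^j-x^k)+D\Big(\sum_j\delta_{x^j}\Big)-\frac{NZ(0)}2-\frac{\pi N(N-1)}{2m^2L^3}.
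\end{equation}
Since $Z(0)\le Cm$, this is at least $-CmN$ when $N\le2\rho L^3$.

Let $G$ have Fourier transform $\hat G=4\pi\theta(k)/(k^2+\kappa^2)$. It is a Yukawa potential convolved with a Gaussian. Thus
\begin{gather*}
0\le G\le Cm,\qquad|\nabla G|\le Cm^2,\qquad\int G=\frac1g,\\
\int G^2=\frac{2\pi}\kappa(1+o(1)),\qquad\int|\nabla^jG|^2\le Cm\quad(j=1,2,3).
\end{gather*}
We shall use the identity
\begin{equation}\label{eq:kappa}
\int_{\R^3}\frac{4\pi\kappa^2}{k^2(k^2+\kappa^2)}\dk=\kappa.
\end{equation}

Let $a_i^0=\one(E_i\le\mu)$. Then $\xi=\sum a_i^0\delta_{x_i}$ is a Poisson process of intensity $\rho$. Define
\[
\phi=G*\xi-\rho/g,\qquad\phi_i=\phi(x_i)-a_i^0G(0),\qquad\sigma^2=\rho\int G^2.
\]
So $\phi_i$ is the potential created at $x_i$ by the other points. One has
\[
\E\phi=0,\qquad\E\phi^2=\sigma^2,\qquad\E\phi^4\le C\sigma^4,\qquad m\ll\sigma\le C\rho^{1/4}.
\]
By Proposition~\ref{pr:nu}(3) and \eqref{eq:scales}, for $\rho$ small,
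\begin{equation}\label{eq:philow}
\phi\ge-\rho/g\ge-\delta_*,\qquad\text{where }\delta_*:=(E_*-\mu)/2\asymp\sE_1.
\end{equation}

We use two facts on Poisson processes \cite[Chapters 4 and 20]{LP}. The first is Mecke's formula
\[
\E\sum_iX(x_i,E_i;\mathcal P\setminus\{i\})=\iint\E X(x,E;\mathcal P)\,dx\,d\nu(E),
\]
with its analogue for pairs. For the second, let $\mathsf D_yX=X(\xi+\delta_y)-X(\xi)$. Then square integrable functionals of $\xi$ satisfy
\begin{equation}\label{eq:cov}
|\Cov(X,X')|\le\rho\int\|\mathsf D_yX\|_{L^2}\|\mathsf D_yX'\|_{L^2}\,dy.
\end{equation}

\subsection{An approximate ground state}

\begin{proposition}\label{pr:up}
One has $L^{-3}\,\E E_\omega(\Lambda,n)\le\mathcal F-\rho\kappa/2+O(\rho^{5/3-})$.
\end{proposition}

\begin{proof}
\emph{Step 1: point charges.} For small $t$,
\[
\E\nu(\mu+t-\phi)=\rho+gt+O(\rho^{1-})(t^2+\sigma^2).
\]
So there is $\mu'=\mu+O(\rho^{1/2-})$ such that $T_x:=\mu'-\phi(x)$ satisfies $\E\nu(T_x)=\rho$. By \eqref{eq:philow}, $T_x\le E_*$. Let $I=\{i;\ E_i+\phi_i\le\mu'\}$. Mecke's formula gives $\E|I|=\rho L^3$ and
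\begin{equation}\label{eq:one}
L^{-3}\,\E\sum_{i\in I}E_i=\mathcal F+\E\int_\mu^{T_0}(E-\mu)\,d\nu=\mathcal F+\frac{g\sigma^2}2+O(\rho^{7/4-}).
\end{equation}
Writing $G$ for $G(x)$, the pair density of $I$ is
\[
\rho_2(x)=\E\iint\one\big(E+G\one_{E'\le\mu}\le T_0\big)\,\one\big(E'+G\one_{E\le\mu}\le T_x\big)\,d\nu(E)\,d\nu(E').
\]
Replace both inner indicators by $1$. This changes the integrand only if $E'\in(\mu,T_x]$ and $E\in(T_0-G,T_0]$, or in the symmetric situation. The error is thus $O(\rho^{2-})\sigma G$. By Taylor's formula,
\begin{align*}
\rho_2(x)&=\E\,\nu(T_0-G)\nu(T_x-G)+O(\rho^{9/4-})G\\
&=\E\,\nu(T_0)\nu(T_x)-2g\rho G+O(\rho^{9/4-})G.
\end{align*}
Write $\nu(T_x)=-g\phi(x)+r_x$. Taylor's formula also gives $\|\mathsf D_yr_x\|_{L^2}=O(\rho^{5/4-})G(x-y)$. Applying \eqref{eq:cov} to the terms that contain $r$, we obtain
\begin{equation}\label{eq:pair}
\rho_2-\rho^2=g^2\rho\,G*G-2g\rho\,G+O(\rho^{9/4-})\,G+O(\rho^{13/4-})\,G*G.
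\end{equation}
The mean Coulomb energy of $I$ per unit volume is $\frac12\int v(\rho_2-\rho^2)$. Since $\int|v|G\le C/\kappa$ and $\int|v|\,G*G\le C/(\kappa g)$, the errors in \eqref{eq:pair} contribute $O(\rho^{7/4-})$. The main terms, together with $g\sigma^2/2$, converge as $L\to\infty$ to
\[
\rho\int\Big(\frac g2\hat G^2+\frac{\kappa^2}{k^2}\Big(\frac g2\hat G^2-\hat G\Big)\Big)\dk
=-\frac\rho2\int\frac{4\pi\kappa^2\big(1-(1-\theta)^2\big)}{k^2(k^2+\kappa^2)}\dk.
\]
By \eqref{eq:kappa}, this is $-\rho\kappa/2+O(\rho\kappa^2/m)$. Hence
\begin{equation}\label{eq:class}
L^{-3}\,\E\Big[\sum_{i\in I}E_i+\sum_{i<j\in I}v(x_i-x_j)\Big]\le\mathcal F-\frac{\rho\kappa}2+O(\rho^{5/3-}).
\end{equation}

\emph{Step 2: the number of particles.} By \eqref{eq:pair}, the variance of $|I|$ is $O(L^3)$. If $|I|<n$, add $n-|I|$ independent uniform points, with $E_i=0$. As $\int v=0$, the mean energy is unchanged. If $|I|>n$, keep a uniformly chosen subset of size $n$. On average, this multiplies the pair energy by $n(n-1)/(|I|(|I|-1))$. By \eqref{eq:ewald}, the energy increases by at most $C_\rho(|I|-n)_+(1+|I|/L^3)$, which has mean $o(L^3)$.

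We may thus assume $|I|=n$ in \eqref{eq:class}. The set $I$ is contained in the union of $\mathcal P$ and $n$ independent uniform points. So its $k$-point densities are $O(\rho^{k-})$ for $k\le3$.

\emph{Step 3: orbitals.} Give each matched point of $I$ the orbital $\psi_i$. Suppose a unit cube contains $k$ other points of $I$. At most one ball $B_i$ meets this cube. In the span of its first $k+1$ Dirichlet modes, choose $k$ orthonormal functions orthogonal to the corresponding $\psi_i$. Their total energy is at most $Ck^2$. The mean of $\sum k^2$ over the cubes is $O(\rho^{2-})L^3$.

Take the Slater determinant of these $n$ orbitals, with all spins equal. The exchange term is non-positive because $\hat v\ge0$. It remains to compare the direct term with the pair energy in \eqref{eq:class}. Let $\varrho_i$ be the density of the $i$-th orbital. It is supported in $B(x_i,2b)$. We treat the terms of \eqref{eq:ewald} in turn, and give all errors in mean per unit volume.

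In the $Y$ term, the pairs with $|x_i-x_j|\le5b$ contribute $O(\rho^{2-})$ by Hardy's inequality. For the other pairs, smearing changes $Y(x)$ by at most $Cb|x|^{-2}e^{-cm^2|x|^2}$. This contributes $O(\rho^{2-})b/m$.

For the self-energies, $|D(\varrho_i)-Z(0)/2|\le Cb^2m^3$. Finally,
\[
D\Big(\sum\varrho_i\Big)\le(1+m)D\Big(\sum\delta_{x_i}\Big)+(1+m^{-1})D\Big(\sum(\varrho_i-\delta_{x_i})\Big).
\]
By \eqref{eq:ewald}, \eqref{eq:pair} and Step 2, $\E D(\sum\delta_{x_i})\le Cmn$. Moreover, $\varrho_i-\delta_{x_i}$ is the divergence of a vector measure of total variation at most $2b$, supported in $B(x_i,2b)$. Since $k^2\hat Z\le4\pi\theta$, it follows that
\[
D\Big(\sum(\varrho_i-\delta_{x_i})\Big)\le Cb^2m^3\sum_{i,j\in I}e^{-m^2|x_i-x_j|^2/2}.
\]
The right side has mean $O(\rho^{2-})L^3$. Altogether, the errors are $O(\rho^{5/3-})$.
\end{proof}

\subsection{The lower bound}
For a matched point $i$, let $N_i=\sum_j(\Pi_i)_j$. Its spectrum lies in $\{0,1,2\}$. Define the projectors
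\[
s_i=\one(N_i\ge1),\qquad d_i=\one(N_i=2),\qquad o_i=\one(Q_{B_i}\ge1).
\]
Then $N_i=s_i+d_i$ and $s_i\le o_i$. For unmatched points, set all these operators to $0$. For all $i$, let
\[
e_i=E_i+\phi_i-\mu,\qquad a_i=\one(e_i\le0).
\]
Deviations from the occupation $(a_i)$ are measured by the non-negative operator
\[
\mathcal S=\delta_*\Big(n-\sum_io_i\Big)+\sum_i\Big[(E_*-E_i)(o_i-s_i)+E_*d_i+\tfrac12|e_i|\,|o_i-a_i|\Big].
\]

\begin{proposition}\label{pr:low}
One has $H\ge\mathcal L+\mathcal S$, where $\mathcal L$ is a real random variable with
\[
L^{-3}\,\E\mathcal L\ge\mathcal F-\rho\kappa/2-O(\rho^{19/12-}).
\]
\end{proposition}

\begin{proof}
We write $\mathrm{Err}$ for any random variable with $\E|\mathrm{Err}|=O(\rho^{19/12-})L^3$.

\emph{Step 1: the one-particle energy.} By \eqref{eq:hlow}, Proposition~\ref{pr:poisson} and the Pauli principle,
\[
\sum_jh_j\ge E_*n-\sum_i(E_*-E_i)N_i-\mathrm{Err}.
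\]
For $x,y\in B_i$, one has $Y(x-y)\ge1/(2|x-y|)$. So the Cauchy--Schwarz inequality and \eqref{eq:orb} give
\[
\Pi_i\otimes\Pi_i\le C\ell\,\one_{B_i\times B_i}\,Y(x-y).
\]
Now $d_i=\sum_{j<k}(\Pi_i)_j(\Pi_i)_k$ and $\ell E_*\to0$. Hence the $Y$ energy of the pairs that lie in a common ball $B_i$ is at least $2E_*\sum d_i$. Adding this energy to $\sum h_j$, we get the lower bound
\begin{multline}\label{eq:s1}
\mu n+2\delta_*\Big(n-\sum o_i\Big)+\sum o_i(E_i-\mu)\\
+\sum\big[(E_*-E_i)(o_i-s_i)+E_*d_i\big]-\mathrm{Err}.
\end{multline}

\emph{Step 2: the short range part.} Let $Y^-(x)=\inf_{|y-x|\le4b}Y(y)$ and $Y^-_{ij}=Y^-(x_i-x_j)$. We use $o_io_j\ge1-(1-o_i)-(1-o_j)$. The $Y$ energy of the remaining pairs is then at least
\[
\sum_{i<j}a_i^0a_j^0Y^-_{ij}-\sum_ia_i^0(1-o_i)\sum_{j\ne i}a_j^0Y^-_{ij}.
\]
The first sum has mean $\frac12\rho^2L^3\int Y^-$, and $\int(Y-Y^-)\le Cb/m$. So this mean cancels the last term of \eqref{eq:ewald}, up to $O(\rho^{5/3-})L^3$.

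\emph{Step 3: the long range part.} Define $\zeta$ by $\hat\zeta=k^2\hat\xi/(k^2+\kappa^2)$. Then $Z*\zeta=\phi-\bar\phi$, where the spatial average $\bar\phi$ has mean zero and variance $O(L^{-3})$. From $D(\sum\delta_{x^j}-\zeta)\ge0$ we get
\[
D\Big(\sum_j\delta_{x^j}\Big)\ge\sum_j\phi(x^j)-n\bar\phi-D(\zeta).
\]
Select one electron in each occupied ball $B_i$, and use \eqref{eq:philow} for the other electrons. This yields
\[
\sum_j\phi(x^j)\ge\sum_io_i\big(\phi_i+a_i^0G(0)\big)-\delta_*\Big(n-\sum o_i\Big)-2b\sum_i\sup_{B(x_i,2b)}|\nabla\phi|.
\]
One has $\E|\nabla^j\phi|^2\le C\rho m$ for $j=1,2,3$. By Mecke's formula and Sobolev's inequality, the last term has mean $O(\rho^{1-})(m^2+\sqrt{\rho m})L^3=O(\rho^{5/3-})L^3$.

\emph{Step 4: the choice of the occupations.} Let $w_i=G(0)+\sum_{j\ne i}a_j^0Y^-_{ij}$. We set aside the scalar $G(0)\sum a_i^0$. The terms that depend on the $o_i$ and are not yet part of $\mathcal S$ then add up to
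\[
\sum_i\big[o_ie_i-a_i^0(1-o_i)w_i\big].
\]
Write $e_-=\max(-e,0)$. One has
\[
o_ie_i=-(e_i)_-+|e_i|\,|o_i-a_i|,\qquad a_i^0(1-o_i)\le\one(|E_i-\mu|\le|\phi_i|)+|o_i-a_i|.
\]
So the $i$-th term is at least
\[
-(e_i)_-+\tfrac12|e_i|\,|o_i-a_i|-w_i\big[\one(|E_i-\mu|\le|\phi_i|)+\one(|e_i|\le2w_i)\big].
\]
In Mecke's formula, $(\phi_i,w_i)$ does not depend on $E_i$, and
\[
\E w_i^2\le C(m^2+\rho^2m^{-4}+\rho/m)\le C\rho^{2/3}.
\]
Integrating first over $E_i$, we see that the sum of the last terms has mean
\[
O(\rho^{1-})(\rho^{1/3}\sigma+\rho^{2/3})L^3=O(\rho^{19/12-})L^3.
\]
In the same way,
\[
L^{-3}\,\E\sum_i(e_i)_-=\E\int_{-\infty}^{\mu-\phi(0)}\nu(E)\,dE=\int_{-\infty}^\mu\nu(E)\,dE+\frac{g\sigma^2}2+O(\rho^{7/4-}).
\]

\emph{Step 5: the sum.} We have obtained $H\ge\mathcal L+\mathcal S$. Up to $O(\rho^{19/12-})$, the mean of $L^{-3}\mathcal L$ equals
\[
\mathcal F+\rho G(0)-\frac\rho2Z(0)-\frac{g\sigma^2}2-L^{-3}\,\E D(\zeta).
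\]
Since $g\hat G\le\kappa^2/(k^2+\kappa^2)$,
\[
\frac{g\sigma^2}2+L^{-3}\,\E D(\zeta)=\frac\rho{2L^3}\sum_k\hat G\Big(g\hat G+\frac{k^2}{k^2+\kappa^2}\Big)\le\frac\rho2G(0).
\]
Finally, $\lim_{L\to\infty}(G(0)-Z(0))\ge-\kappa$ by \eqref{eq:kappa}.
\end{proof}

\subsection{The proof of Theorem~\ref{th:1}}
Combine Propositions~\ref{pr:nu}, \ref{pr:up} and~\ref{pr:low} with \eqref{eq:dict}, and choose $\eta$ small in terms of $\eps$.\qed

\section{From the energy bounds to the density matrix}\label{s:4}

We now prove Theorem~\ref{th:2}. Propositions~\ref{pr:up} and~\ref{pr:low} imply
\[
\E\langle\mathcal S\rangle=O(\rho^{19/12-})L^3.
\]
In this section, sums run over the matched points. Set
\[
\Pi=\sum\Pi_i,\qquad\Gamma=\sum a_i\Pi_i\in\mathcal G,\qquad p_i=\langle\one(N_i\ne a_i)\rangle.
\]

By \eqref{eq:philow}, each $i$ satisfies $E_*-E_i\ge\delta_*/2$ or $e_i\ge\delta_*/2$. Hence $\sum\langle o_i-s_i\rangle\le4\langle\mathcal S\rangle/\delta_*$. Also,
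\[
\tr\gamma(1-\Pi)\le n-\sum\langle s_i\rangle,\qquad p_i\le\langle|o_i-a_i|\rangle+\langle o_i-s_i\rangle+\langle d_i\rangle.
\]
With $t_i=\rho+\min(|e_i|,1)$, we deduce
\begin{equation}\label{eq:slack}
\E\tr\gamma(1-\Pi)+\E\sum t_ip_i=O(\rho^{19/12-})L^3.
\end{equation}

Let $\psi\perp\psi_i$ be normalized. Then $\langle\psi,\gamma\psi_i\rangle$ is the expectation of an operator of norm at most $2$ that raises $N_i$ by one. Its modulus is therefore at most $4\sqrt{p_i}$. Since $|\langle N_i\rangle-a_i|\le2p_i$, we get $\|(\gamma-\Gamma)\psi_i\|\le C\sqrt{p_i}$. Consequently,
\[
\|\gamma-\Gamma\|_{\tr}\le2\|(\gamma-\Gamma)\Pi\|_{\tr}+\tr\gamma(1-\Pi)\le C\sum\sqrt{p_i}+\tr\gamma(1-\Pi).
\]
Mecke's formula gives $\E\sum t_i^{-1}=O(\rho^{1-})L^3$. By \eqref{eq:slack} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tr}
\E\|\gamma-\Gamma\|_{\tr}=O(\rho^{31/24-})L^3.
\end{equation}
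This proves the first claim.

Now let $E=E_\rho+t\sigma_\rho$. If $|E_i-E|\ge\rho$, then \eqref{eq:orb} shows that $\tr\Pi_i\one(h>E)$ differs from $\one(E_i>E)$ by at most $\tau^2/\rho^2$. The remaining points and the unmatched ones have density $O(\rho^{2-})$. Thus
\begin{align*}
L^{-3}\,\E\tr\Gamma\one(h>E)&=\E\big(\nu(\mu-\phi(0))-\nu(E)\big)_++O(\rho^{2-})\\
&=g\,\E\big(-\phi(0)-t\sigma_\rho\big)_++O(\rho^{3/2-}).
\end{align*}
For $k\ge3$, the $k$-th cumulant of $\phi(0)/\sigma$ is at most $(Cm/\sigma)^{k-2}$. So $\phi(0)/\sigma$ converges, with its moments, to a standard Gaussian as $\rho\to0$. Also $\sigma/\sigma_\rho\to1$. For $\eta$ small, the error \eqref{eq:tr} is $o(g\sigma)L^3$, because $31/24>5/4$. This proves the second claim.\qed

\section{The freezing of the charges}\label{s:5}

Write $E=E_\omega(\Lambda,n)$. A Slater determinant of plane waves gives $E\le Cn$. By \eqref{eq:ewald}, the kinetic energy $\mathcal T$ of $\Psi$ is then at most $Cn$. The Lieb--Thirring inequality $\int\varrho^{5/3}\le C(\mathcal T+n)$ and H\"older's inequality yield
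\begin{equation}\label{eq:lt}
\int_\Omega\varrho\le CL^3\big(|\Omega|/L^3\big)^{2/5}\qquad(\Omega\subset\Lambda).
\end{equation}

\subsection{The cost of removing one electron}
Let $r=c_2\rho^{-1/3}$, where the small constant $c_2$ is fixed below. Call $y\in\Lambda$ \emph{bad} if $B(y,r/8)$ contains no $\frac34$-low site. By Lemma~\ref{le:lif} and independence,
\begin{equation}\label{eq:bad}
\PP(\text{a given unit cube contains a bad point})\le\exp(-\rho^{-1/4+o(1)}).
\end{equation}
Choose a smooth function $p$ with $0\le p\le M+1$ and $|\Delta p|\le C\rho$. We require $p=M+1$ within distance $\rho^{-1/2}$ of the bad set, and $p=0$ beyond distance $3\rho^{-1/2}$. Then, for every $y$, bad or not, some normalized $\psi\in H^1_0(B(y,r/4))$ satisfies
\begin{equation}\label{eq:psi}
\langle\psi,(h-p)\psi\rangle\le\sE_{3/4}.
\end{equation}

\begin{proposition}\label{pr:remove}
For every $x\in\Lambda$, on the space of $n-1$ electrons,
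\[
\mathcal K(x):=H_{n-1}+\sum_jv(x-x^j)+p(x)\ \ge\ E-\sE_{3/4}-C\rho^{1/3}.
\]
\end{proposition}

\begin{proof}
The lowest eigenvalue of $\mathcal K(x)$ is continuous in $x$. Let $k_0$ be its minimum, attained at $y$, and let $\chi$ be a normalized ground state of $\mathcal K(y)$. For a normalized $\chi'$ in the form domain, with density $\varrho_{\chi'}$, set
\[
\Phi_{\chi'}(x)=\langle\chi',\mathcal K(x)\chi'\rangle-k_0.
\]
This function is continuous and non-negative, and
\begin{equation}\label{eq:lap}
\Delta\Phi_{\chi'}=-4\pi\varrho_{\chi'}+O(\rho).
\end{equation}
Since $\Phi_\chi(y)=0$, the mean value formula on the sphere of radius $2r$ gives
\[
0\le\int_{B(y,2r)}\Big(\frac1{|x-y|}-\frac1{2r}\Big)\frac{\Delta\Phi_\chi}{4\pi}\,dx\le C\rho r^2-\frac1{2r}\int_{B(y,r)}\varrho_\chi.
\]
So $\int_{B(y,r)}\varrho_\chi\le1/2$ if $c_2$ is small.

Let $J$ be the piecewise linear function of $\min_j|x^j-y|$ that equals $0$ below $r/2$ and $1$ above $r$. Then $\|J\chi\|^2\ge1/2$ and $|\nabla J|\le2/r$. For $\chi'=J\chi/\|J\chi\|$, the eigenvalue equation gives
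\[
\Phi_{\chi'}(y)=\|\chi\nabla J\|^2/\|J\chi\|^2\le8r^{-2}.
\]
The density $\varrho_{\chi'}$ vanishes in $B(y,r/2)$. By \eqref{eq:lap} and Harnack's inequality,
\[
\Phi_{\chi'}\le C(r^{-2}+\rho r^2)\le C\rho^{1/3}\quad\text{on }B(y,r/4).
\]
Add to $\chi'$ an electron in the orbital $\psi$ of \eqref{eq:psi}. The terms of the antisymmetrized product have disjoint supports. Hence
\[
E\le k_0+\int|\psi|^2\Phi_{\chi'}+\langle\psi,(h-p)\psi\rangle\le k_0+C\rho^{1/3}+\sE_{3/4}.\qedhere
\]
\end{proof}

Every real Lipschitz function $J$ of the positions, symmetric or not, satisfies
\begin{equation}\label{eq:gs}
\langle J\Psi,(H-E)J\Psi\rangle=\|\Psi\nabla J\|^2.
\end{equation}
Take $J=J(x^1)$ and write $H=h_1-p(x^1)+\mathcal K(x^1)$. By Proposition~\ref{pr:remove}, Lemma~\ref{le:agmon} applies to $w(x)=\Psi(x,\cdot)$ with $\beta=3/4-\eps/4$ and $\beta'=3/4-\eps/2$. From now on, \emph{low} means $\beta'$-low. With $\Sigma=S_{\beta'}\cup\supp p$, we obtain
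\begin{equation}\label{eq:agmon}
\int e^{\dist(x,\Sigma)/\ell}\varrho(x)\,dx\le Cn/\sE_1\le L^3.
\end{equation}

\subsection{The disorder pins the local density}
Let $U_z=\sum_ju(x^j-z)$, so that $\partial H/\partial\omega_z=U_z$. Let $e(t)$ be the ground state energy when $\omega_z$ is replaced by $t\in\R$. For $s\in(0,1)$, set
\[
\Delta_z(t)=2e(t)-e(t+s)-e(t-s)\ge0.
\]
Call $z$ \emph{pinned} if $\Delta_z(\omega_z)\le s^{5/4}$.

\begin{lemma}\label{le:pin}
A given site is pinned with probability at least $1-Cs^{1/4}$. If $z$ is pinned, there is a number $u_z$ such that
\[
\pm(U_z-u_z)\le s^{-1}(H-E)+s^{1/4}.
\]
\end{lemma}

\begin{proof}
Set $u_z=(e(\omega_z+s)-e(\omega_z-s))/2s$. Then
\[
H\mp sU_z\ge e(\omega_z\mp s)=E\mp su_z-\tfrac12\Delta_z(\omega_z).
\]
This proves the second claim.

The energy is concave in $\omega$ and non-decreasing in each variable. Its partial derivatives add up to $n$ almost everywhere. By translation invariance, $\E e'(\omega_z)=n/L^3\le1$. Choose $t_0$ with $F(t_0)=s^{1/2}$. Since $e'$ is non-negative and non-increasing,
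\[
\E e'(t_0)\le s^{-1/2},\qquad\int_{t_0+s}^\infty\Delta_z(t)\,dt\le s^2e'(t_0).
\]
By Markov's inequality, $z$ fails to be pinned with probability at most $F(t_0+s)+\|f\|_\infty s^{2-1/2-5/4}\le Cs^{1/4}$.
\end{proof}

\subsection{The proof of Theorem~\ref{th:3}}
Set $d=R^{1/2-\eps/2}$ and $s=e^{-d/3\ell}$. The lower bound on $R$ and \eqref{eq:scales} imply that $\rho^{-C}s^{1/10}\le\delta_R$, for any fixed $C$ and $\rho$ small. So it suffices to prove the three estimates with $\rho^{-C}s^{1/10}L^3$ in place of $\delta_Rn$.

\emph{Step 1: the cells.} Link two low sites if their distance is at most $10d$, and consider the resulting clusters. If a site lies in a cluster of diameter larger than $22d^2$, it starts a path of low sites that travels further than $11d^2$. Thin this path by jumping, from each retained site, to the successor of the last site within distance $d$ of it. We get at least $d-1$ steps of length at most $11d$, through sites at mutual distances larger than $d$. As $d^3\le\rho^{-3/4+3\eps/4}$, this has probability at most
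\[
\big(Cd^3\rho^{\beta'+o(1)}\big)^{d-1}\le e^{-d}.
\]

To a cluster $\mathcal C$ we attach its cell, its core and its layer:
\begin{gather*}
K=\{\dist(\cdot,\mathcal C)<3d\},\qquad K^\circ=\{\dist(\cdot,\mathcal C)<2d\},\\
T=\{2d\le\dist(\cdot,\mathcal C)\le4d\}.
\end{gather*}
The sets $K\cup T$ of different clusters are disjoint. Call the cluster and its cell \emph{tame} if
\begin{enumerate}
\item the diameter of $\mathcal C$ is at most $22d^2$;
\item the $5d$-neighborhood of $\mathcal C$ misses $\supp p$ and all unpinned sites;
\item $\langle Q_T\rangle\le s^2$.
\end{enumerate}
The family in the theorem consists of the tame cells. Their diameter is at most $30d^2\le R$.

If (2) holds, then $\dist(T,\Sigma)\ge d$. By \eqref{eq:agmon}, at most $sL^3$ such clusters violate (3). Let $\Omega$ be the $3d$-neighborhood of the union of $\supp p$ and the clusters that are not tame. By \eqref{eq:bad}, Lemma~\ref{le:pin} and the bounds above, $\E|\Omega|\le\rho^{-C}s^{1/4}L^3$.

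Let $O$ be the complement of the union of the tame cores. Every point of $O\setminus\Omega$ is at distance at least $d$ from $\Sigma$. So \eqref{eq:lt} and \eqref{eq:agmon} give
\begin{equation}\label{eq:out}
\E\int_O\varrho\le\rho^{-C}s^{1/10}L^3.
\end{equation}

\emph{Step 2: the charge of a tame cell.} Let $\vartheta_K$ be a $1$-Lipschitz function with values in $[0,1]$, equal to $1$ on $K^\circ$ and to $0$ outside $K\cup T$. Set
\[
\tilde Q=\sum_j\vartheta_K(x^j),\qquad U=\sum_{z\in K}U_z,\qquad q=\sum_{z\in K}u_z.
\]
Both $|\tilde Q-U|$ and $|\tilde Q-Q_K|$ are at most $Q_T$. By Lemma~\ref{le:pin},
\[
\pm(\tilde Q-q)\le Q_T+Cd^6\big(s^{-1}(H-E)+s^{1/4}\big).
\]
Test this inequality on $J_\pm\Psi$, where $J_\pm=\min((\tilde Q-q)_\pm,1)$. One has $|\nabla J_\pm|^2\le Q_T$. With $J=J_++J_-$, \eqref{eq:gs} and (3) yield
\[
\langle J^2|\tilde Q-q|\rangle\le Cd^6s^{1/4}.
\]
Let $q_K$ be an integer nearest to $q$. Considering the cases $Q_T=0$ and $Q_T\ge1$ separately, one finds $|Q_K-q_K|\le8J^2|\tilde Q-q|+3Q_T$. Therefore
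\begin{equation}\label{eq:cell}
\langle|Q_K-q_K|\rangle\le Cd^6s^{1/4}.
\end{equation}
There are at most $L^3$ cells, so \eqref{eq:out} and \eqref{eq:cell} prove \eqref{eq:frozen}.

\emph{Step 3: the density matrix.} Let $P=\one(Q_K=q_K)$ and $P^\perp=1-P$. Let $c(\psi)$ and $c(\psi')$ annihilate spin orbitals supported in $K$ and in $\Lambda\setminus K$, respectively. The vectors $c(\psi)P\Psi$ and $c(\psi')P\Psi$ have different charges in $K$, so they are orthogonal. Hence
\[
\langle c(\psi')\Psi,c(\psi)\Psi\rangle=\langle c(\psi')\Psi,c(\psi)P^\perp\Psi\rangle+\langle c(\psi')P^\perp\Psi,c(\psi)P\Psi\rangle.
\]
Since $\|c(\psi')\|\le\|\psi'\|$, an orthonormal family of $\psi'$ satisfies $\sum|\langle c(\psi')\chi,\chi'\rangle|^2\le\|\chi\|^2\|\chi'\|^2$. Summing first over $\psi'$ and then over $\psi$, we get
\[
\|\one_K\gamma\one_{\Lambda\setminus K}\|_{\rm HS}^2\le C\big(\langle Q_KP^\perp\rangle+\langle Q_K\rangle\langle P^\perp\rangle\big)\le C(1+\langle Q_K\rangle)d^6s^{1/4}.
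\]
The last step uses \eqref{eq:cell} and its consequence $|q_K|\le\langle Q_K\rangle+1$. If $x\in K$ and $|x-y|>R$, then $y\notin K$. For $x$ outside the tame cells, we use $\gamma^2\le2\gamma$ and \eqref{eq:out}. This proves \eqref{eq:decay}.

\emph{Step 4: the stiffness.} We use a trial phase, as in \cite{Le}. Since $H$ is real, we may take $\Psi$ real. Pick $x_K\in K$ for each tame cell, and set
\[
\alpha(x)=\sum_K\vartheta_K(x)\,A\cdot(x-x_K).
\]
Then $A-\nabla\alpha$ vanishes on the tame cores and is bounded by $Cd^2|A|$. In the presence of $A$, the state $e^{-i\sum_j\alpha(x^j)}\Psi$ has energy $E+\int|A-\nabla\alpha|^2\varrho$. So \eqref{eq:kohn} follows from \eqref{eq:out}.\qed

\appendix
\section{Probabilistic estimates on the wells}

\subsection{The proof of Lemma~\ref{le:lif}}
Lifshitz tails for such single-site laws are studied in \cite{BK,KP}. We need the second eigenvalue as well, and give a direct proof based on a Keller-type inequality (cf.\ \cite{DFLP}). Let $s=2a/(a+1)$ and
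\begin{equation}\label{eq:c1}
c_1=\inf\Big\{\frac{(\int|\psi|^s)^{a+1}}{(1-\|\nabla\psi\|^2)^a};\ \psi\in C_c^\infty(\R^3),\ \|\psi\|=1,\ \|\nabla\psi\|<1\Big\}.
\end{equation}
The inequalities of Sobolev and H\"older show that $c_1>0$. H\"older's inequality also gives
\[
\Big(\int|\psi|^s\Big)^{a+1}\le\Big(\int V|\psi|^2\Big)^a\int_{\psi\ne0}V^{-a}.
\]
By scaling, every normalized, compactly supported $\psi\in H^1$ with $\langle\psi,h\psi\rangle\le E$ therefore satisfies
\[
\int_{\psi\ne0}V_\omega^{-a}\ge c_1E^{-a-3/2}.
\]
Let $B=B(0,k\ell)$ and $E=\sE_\beta$. Apply this bound to the first eigenfunction of $B$, or to the positive and negative parts of the second one. By Jensen's inequality, $V_\omega^{-a}\le\sum_j\omega_j^{-a}u(\cdot-j)$, and $\int u=1$. So, for $i=1,2$,
\[
\lambda_i(B)\le E\quad\Longrightarrow\quad\sum_j\omega_j^{-a}\ge i\,c_1E^{-a-3/2}.
\]
The sum runs over the $O(\ell^3)=o(E^{-a-3/2})$ variables that affect $B$. By (H), $\E\exp(c\,\omega_0^{-a})<\infty$ for every $c<c_0$. The exponential Markov inequality gives both upper bounds.

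For the lower bound, take $\psi$ almost optimal in \eqref{eq:c1}, and a ball $B'$ containing its support. Set $W=t(|\psi|+\delta)^{-2/(a+1)}$. Choose $t$ slightly below $(1-\|\nabla\psi\|^2)/\int|\psi|^s$, and $\delta>0$ small. Then $\|\nabla\psi\|^2+\int W|\psi|^2<1$, while $\int_{B'}W^{-a}$ is as close to $c_1$ as we wish.

Consider the event that $\omega_j\le E\,W(\sqrt Ej)$ whenever $\sqrt Ej\in B'$. For $E$ small, it implies $\lambda_1(B)\le E$. The logarithm of its probability is $-(c_0+o(1))E^{-a-3/2}\int_{B'}W^{-a}$.\qed

\subsection{The proof of Proposition~\ref{pr:nu}}
Adding $t$ to every $\omega_j$ adds $t$ to $h$ and preserves the centers. Hence
\[
\nu(E)=\int\one(0\text{ is a center},\ E_0\le0)\prod_jf(\omega_j+E)\,d\omega,
\]
with $O(b^3)$ factors. So $\nu$ is smooth and $\|\nu^{(k)}\|_\infty\le C_kb^{3k}$. Since wells are low, $\nu(E_*)=O(\rho^{1-})$. On the half-line $(-\infty,E_*]$, the Landau--Kolmogorov inequality reads
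\[
\|\nu^{(j)}\|_\infty\le C\|\nu\|_\infty^{1-j/k}\|\nu^{(k)}\|_\infty^{j/k}.
\]
Taking $k\ge2/\eta$ proves (1).

Proposition~\ref{pr:h}, the min-max principle and \eqref{eq:rare} give
\[
\nu(E-\tau)-O(\rho^{2-})\le\mathcal N(E)\le\nu(E+\tau)+O(\rho^{2-}).
\]
This proves (2).

Let $1<\beta'<\beta$. By \eqref{eq:ims}, a center with $E_z\le\sE_\beta$ is $\beta'$-low, so $\nu(\sE_\beta)<\rho$. Now let $1-\eta<\beta<1$. By the proof of Proposition~\ref{pr:h}, each $\beta$-low site lies within $3\ell$ of an irregular site or of a center with $E_z\le\sE_\beta$. So $\nu(\sE_\beta)>\rho$. This locates $\mu$.

To bound $g$, we use a torus of side $L_0=\lfloor\rho^{-1/6}\rfloor$. Let $P(E)$ be the probability that $\inf\operatorname{spec}h\le E$ on this torus. Proposition~\ref{pr:h}, \eqref{eq:rare} and Bonferroni's inequality give
\[
L_0^{-3}P(E)=\nu(E)+O(\rho^{3/2-})\qquad(E\le\sE_{1-\eta/2}).
\]
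When all variables but $\omega_j$ are fixed, the event in question has the form $\{\omega_j\le t_j\}$. Differentiating under the common shift, we find
\[
P'(E)=\sum_j\E f(t_j)\ge c\sum_j\E\big[F(t_j)|\log F(t_j)|\big]\ge c\,P(E)|\log P(E)|.
\]
The last step is the subadditivity of entropy for product measures, applied to the indicator of the event. Integrating over $[\mu,\mu+\rho^{1/4}]$ gives $\nu(\mu+\rho^{1/4})-\nu(\mu)\ge c\rho^{5/4}|\log\rho|$. As $\nu''=O(\rho^{1-})$, this proves (3).\qed

\subsection{The proof of Proposition~\ref{pr:poisson}}
We use a sequential coupling, as in \cite{Se}. Let $X_z=E_z$ if $z$ is a well, and $X_z=\emptyset$ otherwise. The variable $X_z$ is independent of the family $(X_y)_{|y-z|>30b}$.

Enumerate the sites. Let $\mathcal B$ be the event that some predecessor of $z$ within distance $30b$ is a well. Let $T\subset\R$ be a random set determined by the $X_y$ of the predecessors. Outside $\mathcal B$, it equals a set $T'$ determined by the distant predecessors alone. Then $\PP(X_z\in T')=\E\nu(T')$, where $\nu$ is viewed as a measure on $[0,E_*]$. Therefore, by \eqref{eq:rare},
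\[
|\PP(X_z\in T)-\E\nu(T)|\le\PP(X_z\ne\emptyset,\ \mathcal B)+\nu(E_*)\PP(\mathcal B)=O(\rho^{2-}).
\]
So the conditional law of $X_z$ given its predecessors is at mean total variation distance $O(\rho^{2-})$ from its law.

Successive maximal couplings now produce an i.i.d.\ family $(X'_z)$ with the same marginals and $\PP(X_z\ne X'_z)=O(\rho^{2-})$. In each unit cube, $X'_z$ can be coupled to the set of energies of the Poisson points, with failure probability at most $C\nu(E_*)^2$. The irregular wells are counted by \eqref{eq:rare}.\qed

\end{document}
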